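\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\fp}{{\bf F}_p}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\xx}{{\bf x}}
\newcommand{\yy}{{\bf y}}
\newcommand{\pair}{(\,\cdot\, , \,\cdot\,)}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Iwasawa theory and the surjectivity of cup products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sharifi proved for $p<1000$ that the cup product pairing on the $p$-units of $\Q(\mu_p)$ is surjective: each element of its target is a single cup product. We extend this to all $p<2^{31}$ and all of the fields $\Q(\mu_{p^n})$. For every odd prime $p$, with no hypothesis, we prove surjectivity onto the minus part of the class group when $n \ge p$, and we show that for large $n$ the first argument can be taken to be $1-\zeta_{p^n}$. We also determine the exact set of values of the whole pairing in these ranges. It is the whole target for large $n$ if and only if Greenberg's conjecture holds for $\Q(\mu_p)^+$.
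\end{abstract}

\section{Introduction}

Let $p$ be an odd prime. For $n \ge 1$, set $F_n = \Q(\mu_{p^n})$, let $\E_n$ be the group of $p$-units of $F_n$, and let $A_n$ be the $p$-part of its class group. The cup product in Galois cohomology with ramification restricted to $p$ defines a pairing
$$
\pair_n \colon \E_n \times \E_n \to A_n \otimes \mu_{p^n}.
$$
This paper is concerned with its set of values.

For $F = F_1$, the pairing was studied by W.\ McCallum and R.\ Sharifi \cite{mcs}. Their conjecture, in the form given in \cite[Conjecture 1.1]{sh07}, is that its projection to $A_1^- \otimes \mu_p$ has values which generate that group. The values of a bilinear map need not form a group, and in \cite{sh07} Sharifi stated the stronger expectation that this projection is a surjective map. Using the Eisenstein ideal and a computation with Hecke operators, he proved for $p<1000$ that $(p,\,\cdot\,)_1$, and hence $\pair_1$, is surjective \cite[Theorem 1.2]{sh07}.

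Later work has dealt with generation, which became a part of Sharifi's conjectures on modular symbols \cite{sh11}. The theorems of T.\ Fukaya and K.\ Kato \cite{fk} and of M.\ Ohta \cite{ohta} yield generation when each odd eigenspace of the unramified Iwasawa module has $\lambda$-invariant at most $1$. By the computations of W.\ Hart, D.\ Harvey, and W.\ Ong \cite{hho}, that covers $p<2^{31}$. See \cite{sh26} for a recent survey. These results express a class as a sum of cup products. Our aim is to express it as one.

Fix primitive roots of unity $\zeta_M$ with $\zeta_{MN}^N = \zeta_M$. Let $\C_n \subseteq \E_n$ be the group of cyclotomic $p$-units, generated by the conjugates of $1-\zeta_{p^n}$. Our first result says that the surjectivity of pairing with $p$ has an analogue, high in the cyclotomic tower, that holds for all primes.

\begin{theorem} \label{thmA}
Let $p$ be any odd prime. For all sufficiently large $n$, every element of $A_n^- \otimes \mu_{p^n}$ equals $(1-\zeta_{p^n},b)_n$ for some $b \in \C_n$.
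\end{theorem}

If the first argument is not prescribed, then we can say how large $n$ needs to be. Let $d$ denote the $p$-rank of $A_1^-$, and let $\varphi$ be Euler's function.

\begin{theorem} \label{thmB}
Suppose that one of the following holds:
\begin{enumerate}
\item[\rm a.] $n > 2\varphi(p-1)$, as is the case if $n \ge p$,
\item[\rm b.] $6d^2 \le p$, and $n \ge 1$ is arbitrary.
\end{enumerate}
Then there exists $a \in \C_n$ such that $(a,\C_n)_n = A_n^- \otimes \mu_{p^n}$.
\end{theorem}

\begin{corollary} \label{corC}
For every odd prime $p<2^{31}$ and every $n \ge 1$, the map $\pair_n \colon \E_n \times \E_n \to A_n \otimes \mu_{p^n}$ is surjective.
\end{corollary}

We can also describe the values outside of the minus part, without assuming Vandiver's conjecture. Let $X$ be the inverse limit of the $A_n$, let $\Gamma_n = \Gal(\Q(\mu_{p^\infty})/F_n)$, and let $B_n$ be the image of $X^{\Gamma_n}$ in $A_n$. It is contained in $A_n^+$.

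\begin{theorem} \label{thmD}
Under either hypothesis of Theorem \ref{thmB}, the set of values of $\pair_n$ on $\E_n \times \E_n$ is the group $(A_n^- \oplus B_n) \otimes \mu_{p^n}$. For large $n$, it equals $(1-\zeta_{p^n},\E_n)_n$. Moreover, the following are equivalent:
\begin{enumerate}
\item[\rm a.] $\pair_n$ is surjective for some $n$,
\item[\rm b.] $(1-\zeta_{p^n},\,\cdot\,)_n$ is surjective for all sufficiently large $n$,
\item[\rm c.] $X^+$ is finite, that is, Greenberg's conjecture holds for $F^+$ and $p$.
\end{enumerate}
\end{theorem}

We do not prove Sharifi's expectation at the level $n=1$ for every $p$. Any counterexample has $p>2^{31}$ and $d > \sqrt{p/6}$, hence $d>18000$, while the largest value of $d$ found in \cite{hho} is $9$. For every $p$, we do show that each element of $A_1^- \otimes \mu_p$ is the norm of a single cup product from $F_2$ (Proposition \ref{leveltwo}).

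We now describe the proofs. C.\ Busuioc \cite{busuioc} and Sharifi \cite{sh11} observed that Steinberg symbols of cyclotomic $p$-units satisfy Manin's relations, and so define a modular symbol. In Section \ref{modsym}, we identify the value of this modular symbol on a path of determinant $N$ with a sum of norms of symbols from higher level. This is a one-variable version of the cocycle of Sharifi and A.\ Venkatesh \cite{sv}, and it is close to the level compatibility of E.\ Lecouturier and J.\ Wang \cite{lw}. We derive the form that we need from the reciprocity law in Milnor $K$-theory.

A prerequisite for surjectivity is that cup products of cyclotomic $p$-units generate $A_1^- \otimes \mu_p$. As this is stated as a conjecture in \cite{sh26}, we prove it in Section \ref{galrep}. If it failed, then cyclotomic units would lift to Selmer classes for a two-dimensional residual representation, and we contradict global reciprocity with the help of an auxiliary prime. The argument draws on the method of Thaine and Kolyvagin (see \cite{rubin}) and on the tame height pairings of B.\ Mazur and J.\ Tate \cite{mt}. It uses a first derivative in a tame direction, where \cite{fk} uses one in the cyclotomic direction.

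There are then two ways to pass from sums to single values. In Section \ref{onezeta}, we cut each Manin symbol into four paths of $p$-power determinant, each of which yields the norm of a cup product with $1-\zeta_{p^n}$. This gives Theorem \ref{thmA}. Paths of $p$-power determinant have been used by M.\ Kim and H.-S.\ Sun \cite{ks} in level prime to $p$, and our use of Dirichlet's theorem to find them resembles arguments on the bounded generation of $\mathrm{SL}_2$, as in \cite{mrs}. In Section \ref{ranks}, we prove Theorem \ref{thmB} by showing that the pairing has large rank in comparison with the size of its target. Theorem \ref{thmD} is deduced in Section \ref{plus}.

\section{Preliminaries} \label{prelim}

Let $E$ be a number field and $S$ a finite set of places of $\Q$ containing $p$ and $\infty$. We write $\mathcal{O}_{E,S}$ for the ring of $S$-integers of $E$ and $G_{E,S}$ for the Galois group of its maximal extension unramified outside $S$. We use the following standard facts \cite{tate, soule}. The map $K_2(\mathcal{O}_{E,S}) \to K_2(E)$ is injective, and there are isomorphisms
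\begin{equation} \label{chern}
K_2(\mathcal{O}_{E,S})/p^m \xrightarrow{\sim} H^2(G_{E,S},\mu_{p^m}^{\otimes 2})
\end{equation}
that take Steinberg symbols of $S$-units to cup products, take norms to corestrictions, and are compatible with enlarging $S$.

Set $\G_n = G_{F_n,\{p,\infty\}}$. The unique prime of $F_n$ over $p$ is principal, so Kummer theory gives
$$
H^1(\G_n,\zp(1)) \cong \E_n \otimes \zp, \qquad H^2(\G_n,\zp(1)) \cong A_n,
$$
and $H^2(\G_n,\mu_{p^m}^{\otimes 2}) \cong A_n \otimes \mu_{p^m}$ for $m \le n$. The case $m=n$ defines $\pair_n$. The case $m=1$ defines its reduction modulo $p$, which we denote by $[\,\cdot\, , \,\cdot\,]_n$. Set
$$
W_n = A_n^- \otimes \mu_p, \qquad d_n = \dim_{\fp} W_n.
$$
For $n \ge m$, we write $N_{n/m}$ for the norm from $F_n$ to $F_m$. We have $\C_m \subseteq \C_n$ and $N_{n/m}(1-\zeta_{p^n}) = 1-\zeta_{p^m}$, so $N_{n/m}\C_n = \C_m$. The pairings are alternating and Galois equivariant, and
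\begin{equation} \label{proj}
N_{n/m}[a,b]_n = [a,N_{n/m}b]_m \qquad (a \in \E_m,\ b \in \E_n).
\end{equation}

Recall that $X_{\Gamma_n} \cong A_n$ and that $X^-$ has no nonzero finite submodule \cite[Propositions 13.22 and 13.28]{washington}. In particular, $N_{n/m}$ identifies $W_m$ with the $\Gal(F_n/F_m)$-coinvariants of $W_n$. By the Ferrero--Washington theorem \cite{fw}, the group $X^-$ is free of some finite rank $\lambda^-$ over $\zp$. Thus $d_n \le \lambda^-$, and $N_{n/m} \colon W_n \to W_m$ is bijective for all $n \ge m$ once $m$ is large.

\begin{lemma} \label{basic}
\begin{enumerate}
\item[\rm a.] The Steinberg symbol of a root of unity of $F_n$ with an element of $\C_n$ is trivial in $K_2(F_n) \otimes \zp$, and $(\C_n,\C_n)_n \subseteq A_n^- \otimes \mu_{p^n}$.
\item[\rm b.] If $a \in \C_m$ satisfies $[a,\C_m]_m = W_m$, then $(a,\C_n)_n = A_n^- \otimes \mu_{p^n}$ for all $n \ge m$.
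\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from $\{z,1-z\} = 0$ for the generators $z$ of $\mu_{p^n}$. Complex conjugation multiplies each element of $\C_n$ by a root of unity, which itself lies in $\C_n$. It therefore fixes $(\C_n,\C_n)_n$, and this gives the second assertion. In part b, the group $[a,\C_n]_n$ is a $\Gal(F_n/F_m)$-submodule of $W_n$ that surjects onto $W_m$ by \eqref{proj}. By Nakayama's lemma, it equals $W_n$. A subgroup of $A_n^- \otimes \mu_{p^n}$ that surjects onto $W_n$ is the whole group.
\end{proof}

\section{Modular symbols} \label{modsym}

In this section, we express norms of Steinberg symbols as sums of symbols of cyclotomic $p$-units. Fix $m \ge 1$, and set $\zeta = \zeta_{p^m}$. For $u,v \in \Z/p^m\Z$, define
$$
f(u,v) = \{1-\zeta^u,1-\zeta^v\} \in K_2(\Z[\zeta,\tfrac{1}{p}]) \otimes \zp
$$
if $u$ and $v$ are nonzero, and set $f(u,v) = 0$ otherwise. For all $u$ and $v$, we have
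\begin{equation} \label{manin}
\begin{gathered}
f(-u,v) = f(u,v) = -f(v,u), \\
f(u,v) = f(u,u+v) + f(u+v,v).
\end{gathered}
\end{equation}
The first line follows from Lemma \ref{basic}a. The second follows from the first if one of $u$, $v$, and $u+v$ is zero. Otherwise, it is the Steinberg relation attached to $(1-\zeta^u) + \zeta^u(1-\zeta^v) = 1-\zeta^{u+v}$.

Let $\xi \colon \Z^2 \to \Z/p^m\Z$ be a homomorphism. Given primitive vectors $s,s' \in \Z^2$, choose a chain $s = s_0, s_1, \ldots, s_l = s'$ with $\det(s_i,s_{i+1}) = \pm 1$, and set
$$
\Phi_\xi(s,s') = \sum_{i=0}^{l-1} f(\xi(s_i),\xi(s_{i+1})).
$$
The Farey triangulation is simply connected, so by \eqref{manin} this depends only on $\pm s$ and $\pm s'$. It is antisymmetric, and $\Phi_\xi(s,s') + \Phi_\xi(s',s'') = \Phi_\xi(s,s'')$.

\begin{proposition} \label{recip}
Let $e_0,e_1$ be a basis of $\Z^2$, and set $u = \xi(e_0)$ and $v = \xi(e_1)$. Let $N$ and $a$ be coprime positive integers, and suppose that $u \neq 0$ and $au-Nv \neq 0$. Then, in $K_2(F_m) \otimes \zp$, we have
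$$
\Phi_\xi(e_0,ae_0-Ne_1) = \sum_{x} N_{F_m(x)/F_m} \{1-x,\,1-\zeta^v x^{-a}\},
$$
where $x$ runs over the solutions of $x^N = \zeta^u$ up to conjugacy over $F_m$.
\end{proposition}

\begin{proof}
Apply the Euclidean algorithm to $a_0 = N$ and $a_1 = a$. This gives $a_{i+1} = a_{i-1} - q_ia_i$ for $1 \le i \le l$, with $a_0,\ldots,a_l$ positive and $a_{l+1} = 0$. Set $e_{i+1} = e_{i-1} - q_ie_i$. Consecutive $e_i$ form bases of $\Z^2$, and $e_{l+1} = \pm(ae_0-Ne_1)$. For a variable $t$, set
$$
y_i = \zeta^{\xi(e_i)}t^{-a_i}, \qquad \text{so that} \qquad y_{i+1} = y_{i-1}y_i^{-q_i}.
$$
The function $y_{l+1}$ is a constant other than $1$, and it lies in the group generated by any two consecutive $y_i$. Hence two consecutive $y_i$ never take the value $1$ at the same point. Consider the element
$$
\Theta = \sum_{i=0}^l \{1-t,\,1-y_i,\,1-y_{i+1}\}
$$
of the Milnor $K$-group $K_3^M(F_m(t))$. The reciprocity law of Bass and Tate (see \cite{bt} and \cite[Section III.7]{weibel}) states that the norms to $K_2(F_m)$ of the residues of $\Theta$ at all closed points of ${\bf P}^1$ have sum zero.

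A symbol has trivial residue at any point where one of its entries takes the value $1$. This disposes of $t=0$, using the first entry, and of $t = \infty$, using the second. Let $x$ be any other point. If $y_i(x) = 1$ for some $1 \le i \le l$, then the two terms of $\Theta$ involving $y_i$ have sum
$$
\left\{1-t,\ 1-y_i,\ \frac{1-y_{i+1}}{1-y_{i-1}}\right\}.
$$
Its last entry takes the value $1$ at $x$, so both terms may be discarded. The pairs of terms discarded for different $i$ are disjoint.

At $x=1$, we have $y_0(1) \neq 1$, and the discarded terms are exactly those for which $\xi(e_i)$ or $\xi(e_{i+1})$ is zero. The residue is therefore $\Phi_\xi(e_0,e_{l+1})$. At a point with $x^N = \zeta^u$, the function $1-y_0$ has a simple zero, and the residue is $-\{1-x,1-y_1(x)\}$. All other residues vanish.
\end{proof}

We record two consequences for $m=1$.

\begin{corollary} \label{tame}
Let $N$ be prime to $p$, and let $z$ and $z'$ be primitive $pN$th roots of unity. The norm of $\{1-z,1-z'\}$ from $\Q(\mu_{pN})$ to $F$ lies in the span of $\{\C_1,\C_1\}$ in $K_2(F) \otimes \zp$.
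\end{corollary}

\begin{proof}
Write $z = \zeta^{u'}\nu$ and $z' = \zeta^{v'}\nu^{-a}$, where $\nu$ has order $N$ and $a \ge 1$ is prime to $N$. Proposition \ref{recip} applies with $u = Nu'$ and $v = v'+au'$. Its right-hand side has one term for each divisor $N'$ of $N$, and that term is a norm of the stated form from $\Q(\mu_{pN'})$. The result follows by induction on $N$.
\end{proof}

\begin{corollary} \label{ordinary}
Let $m=1$, and write $\Phi_{u,v}$ for $\Phi_\xi$ in Proposition \ref{recip}. For $u \in \fp^\times$ and $1 \le a<p$, we have
$$
f(u,au) = \sum_{v \in \fp} \Phi_{u,v}(e_0,ae_0-pe_1).
$$
\end{corollary}

\begin{proof}
Let $x^p = \zeta^u$. By Proposition \ref{recip}, the sum equals
$$
N_{2/1}\{1-x,1-x^{-ap}\} = \{1-\zeta^u,1-\zeta^{-au}\} = f(u,au). \qedhere
$$
\end{proof}

\section{The Galois representation} \label{galrep}

In this section, we prove the generation statement on which the later sections rely.

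\begin{theorem} \label{generate}
For every $n \ge 1$, the set $[\C_n,\C_n]_n$ spans $W_n$.
\end{theorem}

By \eqref{proj} and Nakayama's lemma, it suffices to treat $n=1$. For the rest of the section, we suppose that $[\C_1,\C_1]_1$ spans a proper subspace $J$ of $W_1$, and we derive a contradiction. Note that $p$ is then irregular, so $p \ge 37$.

Let $\omega$ be the mod $p$ cyclotomic character, and use $\zeta_p$ to identify $\mu_p$ with $\fp(\omega)$. We write $D_v$ for the absolute Galois group of $\Q_v$, mapped to global Galois groups through a fixed embedding, and $\delta$ for the coboundary on cochains.

Corestriction from $F$ identifies $W_1$ with the sum of the groups $H^2(G_{\Q,\{p,\infty\}},\fp(\omega^k))$ over even $k$ modulo $p-1$. All of their elements are locally trivial, since they come from the class group. As $J$ is Galois stable, one of these groups has a nonzero linear form $\lambda$ that kills the image of $J$. By Poitou--Tate duality, $\lambda$ is given by pairing with a nonzero, locally trivial class
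$$
\chi \in H^1(G_{\Q,\{p,\infty\}},\fp(\gamma)), \qquad \gamma = \omega^{1-k}.
$$
We represent $\chi$ by a cocycle that vanishes on $D_p$.

We recall the formula for this pairing \cite[Section I.4]{milne}. Let $S \supseteq \{p,\infty\}$ be a finite set such that $\chi = \delta m_v$ on $D_v$ for each prime $v \in S$, and take $m_p = 0$. If $z$ is a locally trivial $2$-cocycle on $G_{\Q,S}$ with values in $\fp(\omega^k)$, then $\chi \cup z = \delta g$ for some cochain $g$, and the pairing of $\chi$ with $z$ is
\begin{equation} \label{pt}
\sum_{v \in S - \{\infty\}} \inv_v(m_v \cup z - g).
\end{equation}
It is unchanged by enlarging $S$, since unramified local $2$-cocycles with finite coefficients are coboundaries.

Choose a prime $q \equiv -1 \bmod p$. Then $\gamma(q) = -1$, so the unramified class $\chi|_{D_q}$ is trivial. By a theorem of L.\ Washington \cite{wa78}, the $p$-part of the class number is bounded in the cyclotomic $\Z_q$-extension of $F$. The $p$-parts of the class groups inject up this tower, so they are eventually constant. We may therefore fix $s \ge 1$, a finite field $\F$ of characteristic $p$, and a Dirichlet character $\rho$ with values in $\F^\times$, of order $q^s$ and conductor $q^{s+1}$, with the following property. If $L_0$ is the field cut out by $\omega$ and $\rho$, then
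\begin{equation} \label{wash}
\text{no character } \omega^t\rho^{\pm 1} \text{ occurs in } \mathrm{Cl}(L_0) \otimes \F.
\end{equation}
Set $M = pq^{s+1}$, and note that $p \nmid \varphi(M)$. Choose odd integers $i,j \not\equiv 1 \bmod (p-1)$ with $i+j \equiv k \bmod (p-1)$, and set
$$
\alpha = \omega^i\rho, \qquad \beta = \omega^j\rho^{-1}.
$$
Then $\alpha\beta\gamma = \omega$, and the three characters are distinct.

Call a prime $\ell \neq p,q$ \emph{admissible} if $\ell \equiv 1 \bmod p$, $\rho(\ell) \neq 1$, $\chi$ vanishes on $D_\ell$, and both $p$ and $q$ are $p$th powers modulo $\ell$. For such an $\ell$, choose a surjection $\psi \colon (\Z/\ell\Z)^\times \to \fp$. As a Galois character, $\psi$ is ramified at $\ell$ and vanishes on $D_p$ and $D_q$. Set
\begin{gather*}
G_\ell = G_{\Q,\{p,q,\ell,\infty\}}, \qquad R = \F[\epsilon]/(\epsilon^2), \\
\tilde\alpha = \alpha(1+\epsilon\psi), \qquad \tilde\beta = \beta(1-\epsilon\psi).
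\end{gather*}
In the next three lemmas, we also allow $\ell = 1$. In that case, we take $G_1 = G_{\Q,\{p,q,\infty\}}$, $R = \F$, $\tilde\alpha = \alpha$, and $\tilde\beta = \beta$, and we omit all conditions at $\ell$.

\begin{lemma} \label{vanish}
Let $\theta = \omega^t\rho^{\pm 1}$. The cohomology groups of $D_q$ and $D_\ell$ with coefficients in $\F(\theta)$ all vanish, and $H^1(G_\ell,\F(\theta)) \to H^1(D_p,\F(\theta))$ is injective. If $t$ is even, then $H^2(G_\ell,\F(\theta)) = 0$.
\end{lemma}

\begin{proof}
Both $\theta$ and $\omega\theta^{-1}$ are nontrivial on $D_q$ and on $D_\ell$. Local duality and the Euler characteristic formula give the first statement. A class in $H^1(G_\ell,\F(\theta))$ that is trivial at $p$ is thus everywhere unramified, so it vanishes by \eqref{wash}. Applying this to $\omega\theta^{-1}$ and using Poitou--Tate duality, we see that $H^2(G_\ell,\F(\theta))$ injects into $H^2(D_p,\F(\theta))$. The latter is zero for even $t$, as $\omega\theta^{-1}$ is then ramified at $p$.
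\end{proof}

The Kummer class of the unit $1-\zeta_{M\ell}$ may be viewed as a class over $\Q(\mu_{M\ell})$ with coefficients in $R(\tilde\alpha)$, or in $R(\tilde\beta)$. We denote its corestrictions to $\Q$ by
$$
x_\ell \in H^1(G_\ell,R(\tilde\alpha)), \qquad y_\ell \in H^1(G_\ell,R(\tilde\beta)).
$$
For admissible $\ell$, the norm relation for cyclotomic units gives
\begin{equation} \label{euler}
x_\ell \equiv (1-\rho(\ell))x_1, \qquad y_\ell \equiv (1-\rho(\ell)^{-1})y_1 \pmod{\epsilon}.
\end{equation}

\begin{lemma} \label{localgen}
The $R$-modules $H^1(D_p,R(\tilde\alpha))$ and $H^1(D_p,R(\tilde\beta))$ are free of rank one, generated by the restrictions of $x_\ell$ and $y_\ell$, respectively.
\end{lemma}

\begin{proof}
On $D_p$, we have $\tilde\alpha = \alpha \neq 1,\omega$, which gives the freeness and the rank. By \eqref{euler} and Lemma \ref{vanish}, it remains to show that $x_1 \neq 0$. Up to a unit, the restriction of $x_1$ to $\Q(\mu_M)$ is the $\omega\alpha^{-1}$-component of $1-\zeta_M$ in $\Q(\mu_M)^\times \otimes \F$.

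The Teichm\"uller lift $\vartheta$ of $\omega\alpha^{-1}$ is even, has order prime to $p$, and has conductor exactly $M$. For such a character, the Gras conjecture, proved in \cite{mw} (see also \cite[Section 3.2]{rubin}), states that the $\vartheta$-component of $1-\zeta_M$ spans a submodule of the $\vartheta$-part of the $p$-completed units whose index is the order of the $\vartheta$-part of the class group. By \eqref{wash}, the index is $1$. This part of the units is free of rank one over $\zp[\vartheta]$, so the component is not a $p$th power. The same argument applies to $y_\ell$.
\end{proof}

Let $T$ be the representation of $G_\Q$ on $\fp e_1 \oplus \fp e_2$ given by
$$
\sigma \mapsto \begin{pmatrix} \gamma(\sigma) & \chi(\sigma) \\ 0 & 1 \end{pmatrix}.
$$
The coefficient of $e_2$ maps $T$ onto the trivial representation, and $T$ is the direct sum of the two coordinate lines as a $D_p$-module.

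\begin{lemma} \label{selmer}
If a class in $H^1(G_\ell,T \otimes R(\tilde\alpha))$ lifts a unit multiple of $x_\ell$, then its restriction to $D_p$ lies in $H^1(D_p,e_2 \otimes R(\tilde\alpha))$. The same holds for $y_\ell$ and $\tilde\beta$.
\end{lemma}

\begin{proof}
Note that $\tilde\alpha\tilde\beta = \omega^k$. By the projection formula, $x_\ell \cup y_\ell$ is an $R$-linear combination of the corestrictions to $H^2(G_\ell,\fp(\omega^k))$ of the cup products of $1-\zeta_{M\ell}$ with its conjugates. By Corollary \ref{tame} and \eqref{chern}, each of these is inflated from the image of $J$. So $x_\ell \cup y_\ell$ is locally trivial and pairs trivially with $\chi$.

Write a cocycle in the given class as $x'e_1+xe_2$, and let $y$ be a cocycle in the class $y_\ell$. Then $\delta x' = -\chi \cup x$, so we may take $z = x \cup y$ and $g = -x' \cup y$ in the $R$-linear extension of \eqref{pt}. We obtain
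$$
\sum_v \inv_v\bigl((m_v \cup x + x') \cup y\bigr) = 0,
$$
where each $m_v \cup x + x'$ is a cocycle on $D_v$. The terms at $q$ and $\ell$ vanish by Lemma \ref{vanish}, which leaves $\inv_p(x' \cup y) = 0$. By Lemma \ref{localgen} and local duality, $x'$ is a coboundary on $D_p$. The other case is symmetric.
\end{proof}

Set $T_\alpha = T \otimes \F(\alpha)$ and $T_\beta = T \otimes \F(\beta)$. The determinant is a perfect equivariant pairing
$$
\langle\,\cdot\, , \,\cdot\,\rangle \colon T_\alpha \times T_\beta \to \F(\omega)
$$
with $\langle e_2,e_2 \rangle = 0$, and we use it to form cup products. By Lemma \ref{vanish}, the groups $H^2(G_1,\F(\alpha\gamma))$ and $H^2(G_1,\F(\beta\gamma))$ vanish. Thus $x_1$ and $y_1$ lift to cocycles $\xx \colon G_1 \to T_\alpha$ and $\yy \colon G_1 \to T_\beta$. A class in $H^2(G_1,\mu_p) = \mathrm{Br}(\Z[1/pq])[p]$ is determined by its invariant at $q$, where $\xx$ is trivial. We may therefore fix a cochain $h$ on $G_1$ with
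$$
\delta h = \xx \cup \yy.
$$

\begin{lemma} \label{cheb}
There exist an admissible prime $\ell$ and $w \in T_\alpha$ such that, on $D_\ell$, we have $\xx = \delta w$, and $h - w \cup \yy$ is a nonzero unramified homomorphism.
\end{lemma}

\begin{proof}
Let $L$ be the field cut out by $T$ over $L_0$, and let $U$ be the subgroup of $G_1$ that fixes $L$. The group $\Gal(L/L_0)$ has order $p$ and is acted upon by $\gamma$, so $H^1(\Gal(L/\Q),\F(\theta)) = 0$ for $\theta = \alpha,\beta$. Hence $x_1$ and $y_1$ are nonzero on $U$. The $\F$-span of the image of the homomorphism $(\xx,\yy) \colon U \to T_\alpha \oplus T_\beta$ is a $G_1$-submodule. Since $\alpha \neq \beta$, it surjects onto $\F(\alpha) \oplus \F(\beta)$. Applying $\tau_0-1$ for a generator $\tau_0$ of $\Gal(L/L_0)$, we see that it is all of $T_\alpha \oplus T_\beta$.

For $\sigma \in U$ and $\tau \in G_1$, we have
$$
h(\sigma\tau) = h(\sigma) + h(\tau) - \langle \xx(\sigma),\yy(\tau) \rangle.
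$$
If $c = \sigma\tau\sigma^{-1}\tau^{-1}$ with $\sigma,\tau \in U$, then $\xx(c) = 0$, $\yy(c) = 0$, and
$$
h(c) = \langle \xx(\tau),\yy(\sigma) \rangle - \langle \xx(\sigma),\yy(\tau) \rangle.
$$
By the previous paragraph, we can choose such a $c$ with $h(c) \neq 0$.

Consider the elements $g \in G_1$ that fix $F(p^{1/p},q^{1/p})$ and satisfy $\chi(g) = 0$ and $\rho(g) \neq 1$. One such is the $p$th power of any element that fixes $F$ and lies outside the kernel of $\rho$. If $g$ is one, then so is $cg$. For each of them, there is a unique $w_g \in T_\alpha$ with $(g-1)w_g = \xx(g)$. Replacing $g$ by $cg$ changes neither $w_g$ nor $\yy(g)$, and it adds $h(c)$ to $h(g)$. We may therefore choose $g$ so that
$$
h(g) - \langle w_g,\yy(g) \rangle \neq 0.
$$
All of the functions involved factor through a finite quotient of $G_1$. By the Chebotarev density theorem, there is a prime $\ell \neq p,q$ whose Frobenius, for a suitable choice of $D_\ell$, agrees with $g$ in that quotient. It is admissible. On $D_\ell$, the cocycle $\xx$ is unramified, so it equals $\delta w_g$. Then $h - w_g \cup \yy$ is an unramified cocycle with values in a trivial module, and it is nonzero on Frobenius.
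\end{proof}

\begin{proof}[Proof of Theorem \ref{generate}]
Take $\ell$ and $w$ as in Lemma \ref{cheb}. By \eqref{euler}, the class $(1-\rho(\ell))^{-1}x_\ell$ contains a cocycle that reduces modulo $\epsilon$ to the $e_2$-coordinate of $\xx$. Together with $\xx$, it defines a cocycle with values in the quotient of $T \otimes R(\tilde\alpha)$ by $\F\epsilon e_1 \cong \F(\alpha\gamma)$. By Lemma \ref{vanish}, this lifts to a cocycle $\xx + \epsilon\xx'$ on $G_\ell$ with values in $T \otimes R(\tilde\alpha)$. The $T_\alpha$-valued cochain $\xx'$ satisfies $\delta\xx' = -\psi \cup \xx$. It follows that
$$
Z = \xx' \cup \yy - \psi \cup h
$$
is a $2$-cocycle on $G_\ell$ with values in $\F(\omega)$. Its invariants at $p$, $q$, and $\ell$ must have sum zero.

On $D_p$ and $D_q$, the character $\psi$ vanishes, so $\xx'$ is a cocycle and $Z = \xx' \cup \yy$. The invariant at $q$ is zero by Lemma \ref{vanish}. The invariant at $p$ is zero because, by Lemma \ref{selmer}, the local classes of both $\xx'$ and $\yy$ come from the line spanned by $e_2$. On $D_\ell$, we have
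$$
Z = (\xx' - \psi \cup w) \cup \yy - \psi \cup (h - w \cup \yy).
$$
The first term is a cup product of cocycles, and it is trivial by Lemma \ref{vanish}. The second is the cup product of a ramified character with a nonzero unramified class, so it is nontrivial by local duality. This is the desired contradiction.
\end{proof}

\section{Cup products with $1-\zeta_{p^n}$} \label{onezeta}

In this section, we prove Theorem \ref{thmA}. Fix $m \ge 1$, and use \eqref{chern} to view $f$ and $\Phi_\xi$ as taking values in $W_m$. For $n \ge m$, set
$$
H_n = N_{n/m}[1-\zeta_{p^n},\C_n]_n \subseteq W_m.
$$
These subgroups increase with $n$, by \eqref{proj} with its arguments interchanged. Let $H$ be their union. It is not clear from the definition that $H$ is stable under $\Gal(F_m/\Q)$, but we shall show that it is all of $W_m$.

\begin{lemma} \label{edge}
Let $s,s' \in \Z^2$ be primitive, with $\det(s,s') = \pm p^j$ for some $j \ge 0$. If $\xi(s) = \pm 1$ or $\xi(s') = \pm 1$, then $\Phi_\xi(s,s') \in H$.
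\end{lemma}

\begin{proof}
We may suppose that $\xi(s) = 1$. If $j=0$, then $\Phi_\xi(s,s') = f(1,\xi(s'))$ lies in $H_m$. If $j \ge 1$, then we extend $e_0 = s$ to a basis in such a way that $s' = ae_0-p^je_1$ with $a \ge 1$. Since $p \nmid a$, Proposition \ref{recip} applies. The polynomial $t^{p^j}-\zeta_{p^m}$ is irreducible over $F_m$, so the sum there has just the one term with $x = \zeta_{p^{m+j}}$. This term lies in $H_{m+j}$.
\end{proof}

\begin{lemma} \label{mutual}
For any $c,c' \in (\Z/p^m\Z)^\times$, there exist positive integers $b \equiv c$ and $D \equiv c'$ modulo $p^m$, each of which is congruent modulo the other to a power of $p$, up to sign.
\end{lemma}

\begin{proof}
By Dirichlet's theorem, there are distinct primes $\ell_1,\ell_2$ that are primitive roots modulo $p^m$ and are $-1$ modulo $4(p-1)$. The closed subgroup of $\Z_{\ell_i}^\times$ generated by $-1$ and $p$ is infinite, so it has a finite index $\iota_i$. This index divides the product of $(\ell_i-1)/2$ and a power of $\ell_i$, and hence it is prime to $p(p-1)$. Thus $\ell_1^{\iota_2}$ and $\ell_2^{\iota_1}$ are again primitive roots modulo $p^m$. Take $b$ to be a power of the first that is congruent to $c$, and $D$ a power of the second that is congruent to $c'$.
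\end{proof}

\begin{proposition} \label{pentagon}
We have $H = W_m$.
\end{proposition}

\begin{proof}
By Theorem \ref{generate}, it suffices to show that $f(u,v) \in H$ for all $u,v \in (\Z/p^m\Z)^\times$. Let $e_0,e_1$ be the standard basis of $\Z^2$, and define $\xi$ by $\xi(e_0) = u$ and $\xi(e_1) = v$.

Apply Lemma \ref{mutual} with $c = u^{-1}$ and $c' = (uv)^{-1}$. After changing the sign of $D$ if necessary, we can find $i \ge m$, $j \ge 0$, and $\varepsilon = \pm 1$ such that
$$
D \equiv -p^{m+i} \bmod b, \qquad b \equiv \varepsilon p^{i+j} \bmod D.
$$
Set $b' = (D+p^{m+i})/b$, which is congruent to $\pm v^{-1}$ modulo $p^m$. The vectors
$$
s_0 = be_0 + p^me_1, \qquad s_1 = p^ie_0 + b'e_1
$$
are primitive, with $\xi(s_0) = 1$, $\xi(s_1) = \pm 1$, and $\det(s_0,s_1) = D$. Since $bb' \equiv p^{m+i} \bmod D$, we have $\varepsilon p^jb' \equiv p^m \bmod D$. Therefore
$$
s = \frac{s_0 - \varepsilon p^js_1}{D}
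$$
lies in $\Z^2$. We compute
$$
\det(e_0,s_0) = p^m, \quad \det(s_0,s) = -\varepsilon p^j, \quad \det(s,s_1) = 1, \quad \det(s_1,e_1) = p^i.
$$
In particular, $s$ is primitive. Lemma \ref{edge} now applies to each of the four terms on the right of
$$
f(u,v) = \Phi_\xi(e_0,s_0) + \Phi_\xi(s_0,s) + \Phi_\xi(s,s_1) + \Phi_\xi(s_1,e_1). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose $m$ so that $N_{n/m} \colon W_n \to W_m$ is bijective for all $n \ge m$. Since $W_m$ is finite, Proposition \ref{pentagon} gives $H_n = W_m$ for all large $n$. For these $n$, we have $[1-\zeta_{p^n},\C_n]_n = W_n$, and we apply Lemma \ref{basic}b.
\end{proof}

\begin{remark}
By \eqref{chern}, the group $W_n$ is the reduction modulo $p$ of the finite group $(K_2(\Z[\mu_{p^n}]) \otimes \zp)^+$. Hence, for large $n$, every element of the latter is a Steinberg symbol $\{1-\zeta_{p^n},b\}$ with $b \in \C_n$. Theorem \ref{thmB} has a similar translation. One may compare H.\ Lenstra's theorem \cite{lenstra} that $K_2$ of a global field consists of symbols, in which the entries are unrestricted.
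\end{remark}

\section{Ranks of the pairings} \label{ranks}

In this section, we prove Theorem \ref{thmB}. We may assume that $p$ is irregular, so that $p \ge 37$. By the \emph{rank} of a linear form on the target of a bilinear map, we mean the rank of the composite bilinear form. For $W_n$, we always use the map $[\,\cdot\, , \,\cdot\,]_n$ on $\C_n/\C_n^p$.

\begin{lemma} \label{count}
Let $V \times V \to W$ be a bilinear map of finite $\fp$-vector spaces. If every nonzero linear form on $W$ has rank at least $\dim W$, then pairing with some $a \in V$ maps $V$ onto $W$.
\end{lemma}

\begin{proof}
An element $a$ fails exactly when it lies in the left kernel attached to one of the $|W|-1$ nonzero forms. Each of these kernels has at most $|V|/|W|$ elements.
\end{proof}

\begin{lemma} \label{growth}
If $\lambda$ is a nonzero linear form on $W_1$, then $\lambda \circ N_{n/1}$ has rank at least $p^{n-1}$. Every nonzero linear form on $W_n$ has rank at least $p^{n-1}/d_n$.
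\end{lemma}

\begin{proof}
Let $\Gamma = \Gal(F_n/F)$. By Theorem \ref{generate}, there are $a,b \in \C_n$ with $\lambda[N_{n/1}a,N_{n/1}b]_1 \neq 0$. By \eqref{proj}, this number is the augmentation of
$$
\sum_{\sigma \in \Gamma} \lambda(N_{n/1}[a,\sigma b]_n)\,\sigma \in \fp[\Gamma].
$$
The latter is therefore a unit of the local ring $\fp[\Gamma]$. The matrix of multiplication by it has entries $\lambda(N_{n/1}[\tau a,\sigma b]_n)$ for $\sigma,\tau \in \Gamma$, which proves the first statement.

The $\Gamma$-conjugates of a nonzero form on $W_n$ all have the same rank. Their span contains a nonzero $\Gamma$-invariant form, which factors through $N_{n/1}$ and is a linear combination of at most $d_n$ of them. The second statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}a]
The invariant $\lambda^-$ is the sum of the $\lambda$-invariants of the $p$-adic $L$-functions of the $(p-3)/2$ nontrivial even characters modulo $p$. B.\ Angl\`es \cite[Theorem 4.5]{angles} proved that each of these is less than $((p-1)/2)^{\varphi(p-1)}$. For $p \ge 37$, we have $\varphi(p-1) \ge \sqrt{p-1}$, and so $2^{\varphi(p-1)+1} \ge p$. Hence
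$$
d_n \le \lambda^- < (p/2)^{\varphi(p-1)+1} \le p^{\varphi(p-1)}.
$$
If $n > 2\varphi(p-1)$, then $p^{n-1}/d_n \ge d_n$. Lemmas \ref{growth}, \ref{count}, and \ref{basic}b give the result.
\end{proof}

The same lemmas give a statement about $W_1$ that is valid for all $p$.

\begin{proposition} \label{leveltwo}
There exists $a \in \C_2$ with $N_{2/1}[a,\C_2]_2 = A_1^- \otimes \mu_p$.
\end{proposition}

\begin{proof}
The relative class number of $F$ is $2p\prod_\theta (-B_{1,\theta}/2)$, with $\theta$ running over the odd characters modulo $p$. Since $|B_{1,\theta}|<p/2$, it is less than $p^p$, and so $d<p$. Apply Lemma \ref{count} and the first statement of Lemma \ref{growth}.
\end{proof}

For $n=1$, a lower bound on the rank has to come from the relations \eqref{manin}. We obtain one from a finite difference analogue of the Wronskian argument for vanishing sums in function fields (cf.\ \cite{bm}). For an even integer $a$ with $2 \le a \le p-3$, set $a^* = p-1-a$ and
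$$
P_a(z) = \frac{(z+1)(z+2)\cdots(z+a^*)}{a^*!} \in \fp[z].
$$
Then $P_a(l) = (-1)^l\binom{a}{l}$ in $\fp$ for $0 \le l \le p-1$.

\begin{lemma} \label{casorati}
Let $\mathcal{A}$ be a set of $t \ge 1$ even integers in $[2,p-3]$, and let $h$ be an integer congruent to none of them modulo $p$. Let
$$
\Psi(z) = \sum_{a \in \mathcal{A}} c_a\bigl(P_a(z) - P_a(h-z)\bigr),
$$
with every $c_a \in \fp^\times$. Let $I$ be a set of at most $p$ consecutive integers that contains no common zero of the $2t$ polynomials $P_a(z)$ and $P_a(h-z)$. If $\Psi$ is nonzero at exactly $t'$ points of $I$, then $|I| < 2t(t+t')$.
\end{lemma}

\begin{proof}
The coefficient of $z^{a^*}$ in $P_a(z)-P_a(h-z)$ is zero, and that of $z^{a^*-1}$ is $(h-a)/(a^*-1)!$, which is not. So our $2t$ polynomials $Q_1,\ldots,Q_{2t}$ are linearly independent, and their span has a basis with the distinct degrees $a^*$ and $a^*-1$ for $a \in \mathcal{A}$. Set
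$$
C(z) = \det\bigl(Q_j(z+i-1)\bigr)_{1 \le i,j \le 2t}.
$$
Pass to that basis, and replace the rows by successive differences. We find that $C$ is nonzero, with
$$
\deg C = \sum_{a \in \mathcal{A}} (2a^*-1) - \binom{2t}{2} = 2\sum_{a \in \mathcal{A}} a^* - 2t^2.
$$
Indeed, its coefficient in this degree is a unit times the Vandermonde determinant of $2t$ degrees that are distinct modulo $p$.

For $z \in \fp$, call $\{z,z+1,\ldots,z+2t-1\}$ the window at $z$. The order of $C$ at $z$ is at least the dimension of the space of linear combinations of the $Q_j$ that vanish on this window. In particular, it is at least the number $\nu(z)$ of the $Q_j$ that do so. Each of $P_a(z)$ and $P_a(h-z)$ has $a^*$ consecutive roots, so
$$
\sum_{z \in \fp} \nu(z) \ge 2\sum_{a \in \mathcal{A}} (a^*-2t+1) = \deg C - (2t^2-2t).
$$
Suppose that the window at $z$ lies in $I$ and that $\Psi$ vanishes on it. Then $\nu(z)<2t$, while $\Psi$ involves every $Q_j$, so $C$ has order at least $\nu(z)+1$ at $z$. There are thus at most $2t^2-2t$ such windows. On the other hand, there are at least $|I|-2t+1-2tt'$ of them.
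\end{proof}

For odd $i$ with $1 \le i \le p-2$, we set
$$
\eta_i = \prod_{u=1}^{p-1} (1-\zeta_p^u)^{u^{i-1}} \in \C_1.
$$
The element $[\eta_i,\eta_j]_1$ lies in the $\omega^{2-i-j}$-eigenspace of $W_1$. By the orthogonality of characters, the $W_1$-valued function $f$ on $\fp^2$ is given by
\begin{equation} \label{expand}
f(u,v) = \sum_{i,j} [\eta_i,\eta_j]_1\, u^{p-i}v^{p-j}.
\end{equation}

\begin{proposition} \label{support}
Let $\lambda$ be a nonzero linear form on $W_1$ that factors through one eigenspace. There are more than $\sqrt{p/6}$ indices $j$ such that $\lambda[\eta_i,\eta_j]_1 \neq 0$ for some $i$.
\end{proposition}

\begin{proof}
Let the eigenspace be that of $\omega^e$, with $e$ even and $0 \le e \le p-3$. Separating the terms of \eqref{expand} with $i=1$ or $j=1$, we write $\lambda \circ f = f_0+f_1$, where
$$
f_0(u,v) = \sum_{a \in \mathcal{A}} c_au^av^{b(a)}, \qquad f_1(u,v) = g(u)v^{p-1} - g(v)u^{p-1}.
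$$
Here, $g$ is an even polynomial with $g(0) = 0$, the $c_a$ are nonzero, and $a$ and $b(a)$ are even integers in $[2,p-3]$. We have $a+b(a) = e$ or $a+b(a) = e+p-1$, according as $a<e$ or $a>e$, and $e \notin \mathcal{A}$. Let $\mathcal{A}'$ be the set of $a \in \mathcal{A}$ with $a>e$. Set $r = |\mathcal{A}|$ and $r' = |\mathcal{A}'|$. It suffices to show that $p<6r^2$.

We claim that $r' \ge 1$. Apply $\lambda$ to the formula of Corollary \ref{ordinary}, computing $\Phi_{u,v}$ with the chain $(e_i)$ from the proof of Proposition \ref{recip}. This chain does not depend on $v$. The contribution of $f_1$ to $\Phi_{u,v}$ telescopes to $g(u)-g(au)$, since $\xi(e_{i+1}) = \xi(e_{i-1}) \neq 0$ whenever $\xi(e_i) = 0$. It therefore disappears in the sum over $v$. If $r'=0$, then the contribution of $f_0$ is a polynomial in $v$ of degree less than $p-1$, and it disappears as well. Then $\lambda \circ f = 0$, contrary to Theorem \ref{generate}. This proves the claim.

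The function $f_1$ satisfies \eqref{manin}, and hence so does $f_0$. Set $\phi(x) = f_0(x,1) = \sum c_ax^a$. By \eqref{manin} and homogeneity, we have
$$
\phi(x) = \phi(1+x) - x^e\phi(1+x^{-1})
$$
for $x \in \fp^\times$. We compare the coefficients of the characters $x \mapsto x^l$, setting $c_l = 0$ for $l \notin \mathcal{A}$. Using that $\binom{a}{l} = 0$ for $a<l$, we obtain
\begin{align*}
(-1)^lc_l &= \sum_{a \in \mathcal{A}} c_a\bigl(P_a(l) - P_a(e-l)\bigr) && (0 \le l \le e), \\
(-1)^lc_l &= \sum_{a \in \mathcal{A}'} c_a\bigl(P_a(l) - P_a(e+p-1-l)\bigr) && (e < l \le p-2).
\end{align*}

In the first range, $P_a(l) \neq 0$ for any $a \in \mathcal{A}'$. Lemma \ref{casorati} applies with $h = e$, $t=r$, and $t' \le r-r'$, and it gives
$$
e+2 \le 2r^2+2r(r-r').
$$
By antisymmetry, $\mathcal{A}'$ contains some $a$ with $2a \ge e+p-1$. For $l$ in the second range, one of $l$ and $e+p-1-l$ is at most $a$, and $P_a$ does not vanish there. Lemma \ref{casorati} applies to $\mathcal{A}'$ with $h = e+p-1$ and $t = t' = r'$, and it gives
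$$
p-1-e \le 4r'^2.
$$
The sum of the two inequalities yields $p+1 \le 6r^2$.
\end{proof}

Proposition \ref{support} says nothing about forms that involve several eigenspaces, so we cannot use Lemma \ref{count}. The following takes its place.

\begin{lemma} \label{greedy}
Let $W$ be an $\fp$-vector space of dimension $D<p$ that is graded by an abelian group. Let $I$ and $J$ be finite subsets of that group, and let $w_{ij} \in W$ be homogeneous of degree $i+j$ for $i \in I$ and $j \in J$. Suppose that, for each nonzero homogeneous linear form $\lambda$ on $W$, there are at least $D$ elements $j \in J$ with $\lambda(w_{ij}) \neq 0$ for some $i$. Then there exist $x_i \in \fp$ such that the vectors
$$
v_j = \sum_{i \in I} x_iw_{ij} \qquad (j \in J)
$$
span $W$.
\end{lemma}

\begin{proof}
Regard the $x_i$ as variables. We show by induction on $D$ that the exterior product of some $D$ of the $v_j$ is nonzero. It is a polynomial of degree $D<p$, so it then has a nonzero value at an $\fp$-point.

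If $D>0$, then we may choose $i_0$ so that $J_0 = \{j \in J \mid w_{i_0j} \neq 0\}$ has $s \ge 1$ elements. The $w_{i_0j}$ with $j \in J_0$ have distinct degrees, so they form a basis of a graded subspace $U$. The hypothesis holds for $W/U$ and $J-J_0$. By induction, there is a set $J_1 \subseteq J-J_0$ of $D-s$ elements for which $\bigwedge_{j \in J_1} v_j$ is nonzero modulo $U$. The $v_j$ with $j \in J_1$ do not involve $x_{i_0}$. Hence the coefficient of $x_{i_0}^s$ in $\bigwedge_{j \in J_0 \cup J_1} v_j$ is
$$
\pm\bigwedge_{j \in J_0} w_{i_0j} \wedge \bigwedge_{j \in J_1} v_j \neq 0. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}b]
Grade $W_1$ by $\Z/(p-1)\Z$, placing the $\omega^{2-k}$-eigenspace in degree $k$. Since $d \le \sqrt{p/6}$, Proposition \ref{support} shows that Lemma \ref{greedy} applies to $w_{ij} = [\eta_i,\eta_j]_1$. Lifting the resulting $x_i$ to integers and setting $a = \prod_i \eta_i^{x_i}$, we have $[a,\C_1]_1 = W_1$. By Lemma \ref{basic}b, this $a$ serves for every $n$.
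\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
For $p<2^{31}$, it is shown in \cite{hho} that Vandiver's conjecture holds, so that $A_n = A_n^-$ for all $n$, and that $d$ equals the index of irregularity of $p$, which is at most $9$. Thus $6d^2 \le p$ if $p>486$. The irregular primes below $486$ are at least $37$ and have index at most $2$ (see the tables in \cite{washington}), so the inequality holds for them too. Now apply Theorem \ref{thmB}b.
\end{proof}

\section{The plus part} \label{plus}

In this section, we prove Theorem \ref{thmD}. Since $X_{\Gamma_n} \cong A_n$ is finite, so is $X^{\Gamma_n}$. It follows that $X^{\Gamma_n} \subseteq X^+$ and $B_n \subseteq A_n^+$. The next lemma is a standard descent computation; see \cite{vauclair} for related results.

\begin{lemma} \label{bockstein}
We have $(\zeta_{p^n},\E_n)_n = B_n \otimes \mu_{p^n}$.
\end{lemma}

\begin{proof}
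Let $\Lambda = \zp[[\Gamma_n]]$, and let $\gamma$ be a topological generator of $\Gamma_n$. By Shapiro's lemma, $H^2(\G_n,\Lambda(1)) \cong X$. The connecting map $\E_n \otimes \zp \to X$ of the sequence
$$
0 \to \Lambda(1) \xrightarrow{\gamma-1} \Lambda(1) \to \zp(1) \to 0
$$
thus has image $X^{\Gamma_n}$. Its composition with $X \to A_n$ is the connecting map of the extension $(\Lambda/(\gamma-1)^2)(1)$ of $\zp(1)$ by itself. Up to sign, this is the cup product with the character $\G_n \to \Gamma_n \cong \zp$. Modulo $p^n$, that character cuts out $F_{2n} = F_n(\zeta_{p^n}^{1/p^n})$. After twisting by a suitable generator of $\mu_{p^n}$, it is therefore the Kummer class of $\zeta_{p^n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The group $\E_n \otimes \zp$ is the product of $\mu_{p^n}$ and its plus part. Two elements of the plus part pair into $A_n^- \otimes \mu_{p^n}$. By Lemma \ref{bockstein}, every value of $\pair_n$ then lies in $(A_n^- \oplus B_n) \otimes \mu_{p^n}$.

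Let $a$ be as in Theorem \ref{thmB}. By Lemma \ref{basic}a, we may multiply $a$ by a root of unity so that its component in $\mu_{p^n}$ is a generator. For large $n$, we may take $a = 1-\zeta_{p^n}$ by Theorem \ref{thmA}, as its component is $\zeta_{p^n}^{1/2}$. The group $(a,\E_n)_n$ contains $A_n^- \otimes \mu_{p^n}$. Pairing $a$ with the plus part of $\E_n \otimes \zp$ and using Lemma \ref{bockstein}, we see that this group projects onto $B_n \otimes \mu_{p^n}$. This proves the first two assertions.

If $\pair_n$ is surjective for some $n$, then the first paragraph shows that $X^{\Gamma_n}$ surjects onto $A_n^+/p^n$. Nakayama's lemma gives $X^+ = X^{\Gamma_n}$, which is finite. Thus a implies c. If $X^+$ is finite, then $\Gamma_n$ acts trivially on it for large $n$, so $B_n = A_n^+$. Thus c implies b, and b clearly implies a.
\end{proof}

\begin{thebibliography}{MRS}
\small

\bibitem[An]{angles} B.\ Angl\`es, On the $p$-adic Leopoldt transform of a power series, \emph{Acta Arith.} {\bf 134} (2008), 349--367.

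\bibitem[BT]{bt} H.\ Bass and J.\ Tate, The Milnor ring of a global field, in \emph{Algebraic $K$-theory II}, Lecture Notes in Math.\ {\bf 342}, Springer, 1973, 349--446.

\bibitem[BM]{bm} W.\ D.\ Brownawell and D.\ Masser, Vanishing sums in function fields, \emph{Math.\ Proc.\ Cambridge Philos.\ Soc.} {\bf 100} (1986), 427--434.

\bibitem[Bu]{busuioc} C.\ Busuioc, The Steinberg symbol and special values of $L$-functions, \emph{Trans.\ Amer.\ Math.\ Soc.} {\bf 360} (2008), 5999--6015.

\bibitem[FW]{fw} B.\ Ferrero and L.\ Washington, The Iwasawa invariant $\mu_p$ vanishes for abelian number fields, \emph{Ann.\ of Math.} {\bf 109} (1979), 377--395.

\bibitem[FK]{fk} T.\ Fukaya and K.\ Kato, On conjectures of Sharifi, \emph{Kyoto J.\ Math.} {\bf 64} (2024).

\bibitem[HHO]{hho} W.\ Hart, D.\ Harvey, and W.\ Ong, Irregular primes to two billion, \emph{Math.\ Comp.} {\bf 86} (2017), 3031--3049.

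\bibitem[KS]{ks} M.\ Kim and H.-S.\ Sun, Modular symbols and modular $L$-values with cyclotomic twists, preprint.

\bibitem[LW]{lw} E.\ Lecouturier and J.\ Wang, Level compatibility in Sharifi's conjecture, arXiv:2208.06921.

\bibitem[Le]{lenstra} H.\ W.\ Lenstra, Jr., $K_2$ of a global field consists of symbols, in \emph{Algebraic $K$-theory}, Lecture Notes in Math.\ {\bf 551}, Springer, 1976, 69--73.

\bibitem[MT]{mt} B.\ Mazur and J.\ Tate, Refined conjectures of the ``Birch and Swinnerton-Dyer type'', \emph{Duke Math.\ J.} {\bf 54} (1987), 711--750.

\bibitem[MW]{mw} B.\ Mazur and A.\ Wiles, Class fields of abelian extensions of $\Q$, \emph{Invent.\ Math.} {\bf 76} (1984), 179--330.

\bibitem[McS]{mcs} W.\ McCallum and R.\ Sharifi, A cup product in the Galois cohomology of number fields, \emph{Duke Math.\ J.} {\bf 120} (2003), 269--310.

\bibitem[Mi]{milne} J.\ Milne, \emph{Arithmetic Duality Theorems}, 2nd ed., BookSurge, 2006.

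\bibitem[MRS]{mrs} A.\ Morgan, A.\ Rapinchuk, and B.\ Sury, Bounded generation of $\mathrm{SL}_2$ over rings of $S$-integers with infinitely many units, \emph{Algebra Number Theory} {\bf 12} (2018), 1949--1974.

\bibitem[Oh]{ohta} M.\ Ohta, $\mu$-type subgroups of $J_1(N)$ and application to cyclotomic fields, \emph{J.\ Math.\ Soc.\ Japan} {\bf 72} (2020), 333--412.

\bibitem[Ru]{rubin} K.\ Rubin, \emph{Euler Systems}, Ann.\ of Math.\ Stud.\ {\bf 147}, Princeton Univ.\ Press, 2000.

\bibitem[Sh1]{sh07} R.\ Sharifi, Iwasawa theory and the Eisenstein ideal, \emph{Duke Math.\ J.} {\bf 137} (2007), 63--101.

\bibitem[Sh2]{sh11} R.\ Sharifi, A reciprocity map and the two-variable $p$-adic $L$-function, \emph{Ann.\ of Math.} {\bf 173} (2011), 251--300.

\bibitem[Sh3]{sh26} R.\ Sharifi, Through the lens of the Eisenstein ideal, arXiv:2610.04943.

\bibitem[SV]{sv} R.\ Sharifi and A.\ Venkatesh, Eisenstein cocycles in motivic cohomology, \emph{Compos.\ Math.} {\bf 160} (2024).

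\bibitem[So]{soule} C.\ Soul\'e, $K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale, \emph{Invent.\ Math.} {\bf 55} (1979), 251--295.

\bibitem[Ta]{tate} J.\ Tate, Relations between $K_2$ and Galois cohomology, \emph{Invent.\ Math.} {\bf 36} (1976), 257--274.

\bibitem[Va]{vauclair} D.\ Vauclair, Cup produit, noyaux de capitulation \'etales et conjecture de Greenberg g\'en\'eralis\'ee, \emph{$K$-Theory} {\bf 36} (2005), 223--244.

\bibitem[Wa1]{wa78} L.\ Washington, The non-$p$-part of the class number in a cyclotomic $\zp$-extension, \emph{Invent.\ Math.} {\bf 49} (1978), 87--97.

\bibitem[Wa2]{washington} L.\ Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Grad.\ Texts in Math.\ {\bf 83}, Springer, 1997.

\bibitem[We]{weibel} C.\ Weibel, \emph{The $K$-book}, Grad.\ Stud.\ Math.\ {\bf 145}, Amer.\ Math.\ Soc., 2013.

\end{thebibliography}

\end{document}
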